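\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{utheorem}{Theorem}

\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\DeclareMathOperator{\Cent}{C}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Conjugacy Classes of the Same Size]{A Polylogarithmic Lower Bound for the Number of Conjugacy Classes of the Same Size}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Conjugacy class sizes, Landau's theorem, probability in finite groups, eigenvalues in linear groups}

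\begin{abstract}
Let $G$ be a finite group, and let $m(G)$ be the greatest number of conjugacy classes of $G$ that have a common size. We show that $m(G)\ge c(\log |G|)^c$ for an absolute constant $c>0$. Apart from the value of $c$ this is best possible, and so it gives the correct rate of growth in the conjecture, stated by Nguyen, that $m(G)$ tends to infinity with $|G|$. We also show that the order of the Frattini quotient of $G$ is at most quasi-polynomial in $m(G)$, and that two random elements of $G$ are conjugate with probability at least $(2m(G))^{-C}$.

The proofs use a lower bound for the probability that a random element of a finite linear group has a non-zero fixed vector.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $G$ be a finite group with $k(G)$ conjugacy classes. We write $m(G)$ for the greatest number of these classes that have a common size. For example, $m(G)=|G|$ if $G$ is abelian, while $m(S_3)=1$. If $g_1,\ldots,g_k$ represent the classes, then the class equation reads
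\begin{equation}
\label{eq:class}
\sum_{i=1}^k \frac{1}{|\Cent_G(g_i)|}=1,
\end{equation}
and $m(G)$ is the greatest number of times that a term occurs in this sum.

Landau deduced from \eqref{eq:class} that $k(G)$ tends to infinity with $|G|$, and Pyber \cite{Pyber} proved that it grows at least as fast as a power of $\log|G|$. In \cite[Conjecture~B]{Nguyen}, Nguyen conjectured that $m(G)$ also tends to infinity. This paper determines how fast it must do so: a bound of Pyber's type is already met by the classes of one size.

Most of our arguments concern the centralizer of a random element of $G$. One step needs a separate result on linear groups, which we state in \S\ref{sec:linear_results}. Logarithms are to base $2$ throughout, and the proofs depend on the classification of finite simple groups.

\subsection{Results on class sizes}

Our main theorem is as follows.

\begin{theorem}
\label{thm:main}
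There is an absolute constant $c>0$ such that every finite group $G$ satisfies
\[ m(G)\ge c\,(\log |G|)^c. \]
\end{theorem}

Only the value of $c$ can be improved. Indeed, for each odd prime $p$, Kov\'acs and Leedham-Green \cite{KLG} constructed a group of order $p^p$ with fewer than $p^3$ conjugacy classes, and such a group has $m(G)<(\log|G|)^3$.

The quotient of $G$ by its Frattini subgroup $\Phi(G)$ obeys a much stronger bound.

\begin{theorem}
\label{thm:frattini}
There is an absolute constant $C$ such that, if $G$ is a finite group and $m=m(G)$, then $\log |G:\Phi(G)|$ and $\log k(G)$ are both at most $C(\log 2m)^C$. If $G$ is soluble then $|G:\Phi(G)|\le (2m)^C$.
\end{theorem}

The last assertion cannot be extended to all groups, because $\Phi(S_n)=1$ and $m(S_n)\le k(S_n)=2^{O(\sqrt n)}$.

Let $\kappa(G)$ be the probability that two independent, uniformly random elements of $G$ are conjugate. Our third theorem says that this probability can be small only if some class size is often repeated.

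\begin{theorem}
\label{thm:kappa}
There is an absolute constant $C$ such that every finite group $G$ satisfies $\kappa(G)\ge (2m(G))^{-C}$.
\end{theorem}

Here again the bound has the right shape, since $\kappa(G)=1/m(G)$ for abelian groups.

Our method comes from the study of $\kappa(G)$ by Blackburn, Britnell and Wildon \cite{BBW}. They treat the terms of \eqref{eq:class} as a probability distribution, and compare it both with extremal distributions and with the distribution for a quotient group. This suits our problem, whose first difficulty is that $m(G)$ can increase on passing to a quotient. A bound on $m(G)$ limits the probability of having a large centralizer, and limits of this kind are inherited by quotients. We also take from \cite{BBW} the observation that a permutation of small degree can be completed by one long cycle to an element of $S_n$, while losing a factor of only $n$ in probability. It is used in Lemmas~\ref{lemma:long_cycle} and~\ref{lemma:other}.

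\subsubsection*{Background.}
Jaikin-Zapirain \cite{Jaikin05} proved that the order of a soluble group $G$ is bounded in terms of $m(G)$. Nguyen \cite{Nguyen} proved the same for simple groups, and showed that $|G|$ is bounded in terms of the largest value of $m(G/N)$ over all normal subgroups $N$. These are finiteness statements, and we do not use them. For $p$-groups, a lower bound for $m(G)$ of order $\log\log|G|/\log\log\log|G|$ follows from the bound on $k(G)$ in \cite{Jaikin11}. We know of no earlier bound of the strength of Theorem~\ref{thm:main}, even in this case.

The groups with $m(G)=1$ are the subject of Markel's conjecture \cite{Markel} that $S_3$ is the only non-trivial example. The soluble case was settled by Zhang \cite{Zhang} and by Kn\"orr, Lempken and Thielcke \cite{KLT}, and Damele \cite{Damele} has recently announced a proof in general. The analogue of Nguyen's conjecture for character degrees is a theorem of Moret\'o \cite{Moreto} and Craven \cite{Craven}. There the hypothesis does pass to quotients.

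Pyber's bound on $k(G)$ was sharpened by Keller \cite{Keller} and by Baumeister, Mar\'oti and Tong-Viet \cite{BMT}. Lemma~\ref{lemma:many_classes} below follows the pattern of their arguments.

\subsection{A result on linear groups}
\label{sec:linear_results}

To bound the Fitting subgroup of $G$ we need many elements of $G$ to have fixed points on a given chief factor. They are supplied by the following theorem.

\begin{theorem}
\label{thm:eigenvalue}
Let $K$ be an algebraically closed field of characteristic $p>0$, and let $H$ be a finite subgroup of $\GL_d(K)$, where $d\ge1$. Suppose that every eigenvalue of every element of $H$ has multiplicative order at most $e$, and let $y\ge\max(4,d,\log|H|)$. Then the proportion of elements of $H$ having $1$ as an eigenvalue is at least
\[ e^{-2}\,2^{-C(\log y)^3}, \]
where $C$ is an absolute constant.
\end{theorem}

Some power of $e$ must appear, as a group of scalar matrices shows.

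\subsubsection*{Background.}
For classical groups on their natural modules this proportion was studied in detail by Neumann and Praeger \cite{NeumannPraeger}. We need an estimate that is valid for all groups and all modules, but it may be much less precise. For groups of Lie type we average over maximal tori, a device used by Lehrer \cite{Lehrer} and by Niemeyer and Praeger \cite{NiemeyerPraeger}.

\subsection{Structure of the paper}

In \S\ref{sec:prelim} we turn the bound on class multiplicities into inequalities that survive in quotients. These are applied to the non-abelian composition factors in \S\ref{sec:nonabelian}, and to the Frattini quotient in \S\ref{sec:frattini}. Theorem~\ref{thm:eigenvalue} is proved in \S\ref{sec:eigenvalue}, and is used in \S\ref{sec:fitting} to bound the Fitting subgroup. The other three theorems are deduced in \S\ref{sec:proofs}, and \S\ref{sec:final} lists some questions that remain.

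\section{Preliminaries on centralizer orders}
\label{sec:prelim}

From now on $G$ is a non-trivial finite group, $m=m(G)$, and $s$ is the number of primes dividing $|G|$. We set
\[ \ell=2+\log m+\log\log|G|. \]
Since $1\le s\le\log|G|$, we have $\ell\ge2$ and $m(s+1)\le 2^\ell$. All implied constants are absolute, and constant factors may be absorbed into $\ell^{O(1)}$. Theorem~\ref{thm:main} amounts to the assertion that $\ell=O(\log 2m)$.

We write $|g|$ for the order of an element $g$. Probabilities and expectations refer to a uniformly random element of the group in question. For real $u$, let
\[ Z_G(u)=\sum_{i=1}^k|\Cent_G(g_i)|^{-u}=\E\,|\Cent_G(g)|^{1-u}. \]
Thus $Z_G(0)=k(G)$ and $Z_G(2)=\kappa(G)$. Our first lemma extends the quotient inequality of \cite[Lemma~3.1]{BBW} from $\kappa$ to other power sums.

\begin{lemma}
\label{lemma:quotient}
If $N$ is normal in $G$ then $|\Cent_{G/N}(gN)|\le|\Cent_G(g)|$ for all $g\in G$. Hence $\kappa(G)\le\kappa(G/N)$, and $Z_{G/N}(u)\le Z_G(u)$ whenever $u\le1$.
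\end{lemma}

\begin{proof}
A random element $h$ is conjugate to $g$ with probability $1/|\Cent_G(g)|$. This event implies that $hN$ is conjugate to $gN$, which has probability $1/|\Cent_{G/N}(gN)|$. The other assertions follow on taking expectations.
\end{proof}

\begin{lemma}
\label{lemma:euler}
For every real $u>0$ and every positive integer $L$ we have
\[ Z_G(u)\le m\prod_{i=2}^{s+1}(1-i^{-u})^{-1}
\qquad\text{and}\qquad
\P\bigl(L\text{ divides }|g|\bigr)\le\frac{m(s+1)}{L}. \]
\end{lemma}

\begin{proof}
Let $\mathcal{D}$ be the set of positive integers all of whose prime factors divide $|G|$. The $j$th smallest prime divisor of $|G|$ is at least $j+1$, so
\[ \sum_{t\in\mathcal{D}}t^{-u}\le\prod_{i=2}^{s+1}(1-i^{-u})^{-1}. \]
Every centralizer order lies in $\mathcal{D}$ and belongs to at most $m$ classes. This gives the first inequality. If $L$ divides $|g|$ then $|\Cent_G(g)|=Lt$ for some $t\in\mathcal{D}$. The probability of this is at most $m\sum_{t\in\mathcal{D}}1/(Lt)$, and the product above equals $s+1$ when $u=1$.
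\end{proof}

\begin{corollary}
\label{cor:sums}
\emph{(i)} If $Q$ is a quotient of $G$ and $x\ge\max(s,\log|Q|)$, then
\[ \log k(Q)\le\log m+s\log(4x/s). \]
\emph{(ii)} If $0<\delta\le1/2$ then
\[ \log\bigl(1/\kappa(G)\bigr)\le\delta^{-1}\log m+3\delta^{-2}(s+1)^\delta. \]
In particular $\kappa(G)\ge2^{-7\ell^2}$.
\end{corollary}

\begin{proof}
For (i) we use Rankin's trick, with $u=s/x\le1$. We have $1-i^{-u}\ge1-2^{-u}\ge u/2$ for $i\ge2$, and so the last two lemmas give
\[ k(Q)\le|Q|^uZ_Q(u)\le 2^s m(2/u)^s. \]

For (ii), Jensen's inequality shows that $\kappa(G)\ge Z_G(1-\delta)^{-1/\delta}$. Since $-\log(1-t)\le3t$ for $0\le t\le2^{-1/2}$, Lemma~\ref{lemma:euler} gives
\[ \log Z_G(1-\delta)\le\log m+3\sum_{i=2}^{s+1}i^{\delta-1}\le\log m+3\delta^{-1}(s+1)^\delta. \]
The final assertion is the case $\delta=1/\ell$.
\end{proof}

If $S$ is a non-abelian composition factor of $G$, then some quotient of $G$ has a minimal normal subgroup $T_1\times\cdots\times T_t$ with each $T_i\cong S$. We use this in the next lemma and again in \S\ref{sec:nonabelian}.

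\begin{lemma}
\label{lemma:generators}
\emph{(i)} If $Q$ is a quotient of $G$ and $h\in Q$, then the generators of $\langle h\rangle$ lie in at most $m$ conjugacy classes of $Q$.

\emph{(ii)} If $S$ is a non-abelian composition factor of $G$ and $h\in S$, then the generators of $\langle h\rangle$ lie in at most $m|\Out(S)|$ conjugacy classes of $S$.
\end{lemma}

\begin{proof}
Lift $h\in Q$ to $g\in G$. The generators of $\langle g\rangle$ have a common centralizer, so they lie in at most $m$ classes. Each generator of $\langle h\rangle$ is the image of one of them, and this proves (i). For (ii), identify $S$ with $T_1$. An element that conjugates one non-identity element of $T_1$ to another must normalize $T_1$. By (i), the generators therefore lie in at most $m$ orbits of $\Aut(S)$.
\end{proof}

Three standard estimates will be used without comment. Euler's function satisfies $\varphi(e)\ge\sqrt{e/2}$. If $N$ is normal in a finite group $X$, then $k(X)\ge k(X/N)$ and $k(X)\ge k(N)/|X:N|$. Finally, if $S$ is a non-abelian simple group then $\Out(S)$ is soluble and has order $O(\log|S|)$.

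\section{Non-abelian composition factors}
\label{sec:nonabelian}

\subsection{Alternating groups}

We show that symmetric groups violate the second inequality of Lemma~\ref{lemma:euler} by a wide margin. Nguyen \cite[Lemma~2.2]{Nguyen} used a long cycle to construct many classes of equal size. Since the order of a centralizer is not controlled on lifting to $G$, we need instead a large common divisor of the element orders.

\begin{lemma}
\label{lemma:long_cycle}
Let $n$ be sufficiently large, let $k=\lfloor n^{1/4}\rfloor$, and let $L$ be the product of the first $2k$ odd primes. In each coset of $A_n$ in $S_n$, the proportion of elements whose order is divisible by $L$ is at least $2^k/(nL)$.
\end{lemma}

\begin{proof}
Divide the $2k$ primes into pairs, which can be done in at least $2^{k-1}$ ways. For each pair $\{p,q\}$ take a cycle of length $pq$. The primes are $O(k\log k)$, so these cycles have total length $O(k^3\log^2k)$, which is less than $n/2-1$. Cover the remaining points either by one cycle, or by one cycle and a fixed point. Exactly one of these choices gives a permutation in the required coset.

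The cycle lengths of this permutation are distinct, so the order of its centralizer is their product, which is at most $nL$. Its class therefore makes up at least $2/(nL)$ of the coset. Its order is divisible by $L$, and different pairings give different classes.
\end{proof}

\begin{proposition}
\label{prop:alternating}
If $A_n$ is a composition factor of $G$ then $n=O(\ell^4)$.
\end{proposition}

\begin{proof}
We may assume that $n$ is large. Let $Q$ be a quotient of $G$ with a minimal normal subgroup $M=T_1\times\cdots\times T_t$, where $T_i\cong A_n$. Fix $h\in Q$, and let $j$ be the length of the orbit of $T_1$ under $\langle h\rangle$. For uniformly random $z\in M$ we have
\[ (zh)^j=z\,(hzh^{-1})\cdots(h^{j-1}zh^{1-j})\,h^j. \]
For $0<i<j$, the $T_1$-coordinate of $h^izh^{-i}$ does not depend on the $T_1$-coordinate of $z$. Hence the automorphism of $T_1$ induced by $(zh)^j$ is uniformly distributed on a coset of $A_n$ in $\Aut(T_1)\cong S_n$. The order of this automorphism divides $|zh|$, and so divides the order of every preimage of $zh$ in $G$.

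Averaging over $h$, we find from Lemmas~\ref{lemma:long_cycle} and~\ref{lemma:euler} that
\[ \frac{2^k}{nL}\le\frac{m(s+1)}{L}. \]
Thus $\lfloor n^{1/4}\rfloor\le\ell+\log n$, and the result follows.
\end{proof}

\subsection{Groups of Lie type}

The use of cyclic tori in the next proof goes back to \cite{Moreto} and \cite[Lemma~2.1]{Nguyen}. The facts we need about groups of Lie type may be found in \cite{MalleTesterman}.

\begin{proposition}
\label{prop:simple}
If $S$ is a non-abelian composition factor of $G$ then $\log|S|=O(\ell^5)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:alternating} we may assume that $S$ is of Lie type and has large order. Suppose that $h\in S$ has order $e$ and is conjugate in $S$ to at most $t$ generators of $\langle h\rangle$. Then no class contains more than $t$ of these generators, so Lemma~\ref{lemma:generators}(ii) gives
\begin{equation}
\label{eq:torus}
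\sqrt{e/2}\le\varphi(e)=O(mt\log|S|).
\end{equation}

Suppose first that $S=\Omega/Z(\Omega)$, where $\Omega\le\SL_d(q)$ is a quasisimple classical group on its natural module and $d\ge10$. (In the unitary case $q$ is a square.) Let $k=\lfloor d/2\rfloor-1$. A Levi subgroup of $\Omega$ contains a copy of $\SL_k(q)$ that acts naturally on a $k$-dimensional subspace and fixes a non-zero vector. In it we choose an element $\hat h$ of a Singer cycle, of order
\[ e=(q^k-1)/(q-1)\ge q^{d/4}. \]
The eigenvalues of $\hat h$ include $1$ and an element $\zeta$ of order $e$. No non-identity power of $\hat h$ is scalar, so its image $h\in S$ has order $e$. If $h^j$ is conjugate to $h$, then $\hat h^j$ is conjugate to a scalar multiple of $\hat h$, and so $\zeta^j$ is a ratio of two eigenvalues of $\hat h$. We may therefore take $t=d^2$. Since $\log|S|\le d^2\log q$, it follows from \eqref{eq:torus} that $d\log q=O(\log2m)$. Hence $\log|S|=O(\ell^2)$.

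In the remaining cases $S$ lies in a simple algebraic group of bounded rank, and $\log|S|=O(\log q)$, where $\F_q$ is the field of definition. There is a semisimple element $h\in S$ of order at least $(q-1)/2$: we may find it in a subgroup $\SL_2(q)$ or $\mathrm{PSL}_2(q)$, or in the torus of order $q-1$ of a Suzuki group. The powers of $h$ lie in one maximal torus, and conjugate elements of a maximal torus are conjugate under the Weyl group. So $t=O(1)$, and \eqref{eq:torus} gives $\log q=O(\log2m)$.
\end{proof}

\subsection{The number of non-abelian chief factors}

We need Rowley's theorem \cite{Rowley} that a finite group with a fixed-point-free automorphism is soluble.

\begin{proposition}
\label{prop:few_primes}
A chief series of $G$ has at most $7\ell^3$ non-abelian factors. Hence at most $\ell^{O(1)}$ primes divide the order of some non-abelian composition factor of $G$.
\end{proposition}

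\begin{proof}
Suppose that a quotient $Q$ has $\tau$ non-abelian minimal normal subgroups. Their product is direct, and by Rowley's theorem each element of $Q$ centralizes a non-identity element in each of them. So every centralizer in $Q$ has order at least $2^\tau$, and $\kappa(G)\le\kappa(Q)\le2^{-\tau}$. By Corollary~\ref{cor:sums}(ii) we have $\tau\le7\ell^2$.

Let $R_1$ be the soluble radical of $G$. Recursively, let $M_i/R_i$ be the socle of $G/R_i$, and let $R_{i+1}/M_i$ be the soluble radical of $G/M_i$. Suppose that $M_i/R_i$ has $t_i\ge1$ simple factors. The kernel of the action of $G$ on these factors is soluble modulo $M_i$. So the non-abelian composition factors of $G/M_i$ are those of a subgroup of $S_{t_i}$. Each has order divisible by $4$, whence $4^{t_{i+1}}$ divides $t_i!$ and $t_{i+1}<t_i/2$. Since $t_1\le\log|G|$, at most $\ell$ of the sections $M_i/R_i$ are non-trivial. Each contributes at most $7\ell^2$ chief factors, which proves the first assertion. The second follows from Proposition~\ref{prop:simple}.
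\end{proof}

\section{A bound on the Frattini quotient}
\label{sec:frattini}

In this section $Q=G/\Phi(G)$, and from now on $x=\log|Q|$. Every prime dividing $|G|$ divides $|Q|$, so $s\le x$. We shall compare the upper bound for $k(Q)$ in Corollary~\ref{cor:sums}(i) with two lower bounds, which rest on the following results.

\begin{utheorem}[Keller {\cite[Theorem B]{Keller}}]
There is a constant $\beta>0$ such that $k(R)\ge|R|^\beta$ for every finite soluble group $R$ with $\Phi(R)=1$.
\end{utheorem}

\begin{utheorem}[Babai and Pyber {\cite[Theorem 1]{BabaiPyber}}]
There is a constant $\gamma>0$ with the following property. If $n\ge5$, and a permutation group of degree $t$ has no alternating composition factor of degree greater than $n$, then it has at least $2^{\gamma t/n}$ orbits on subsets.
\end{utheorem}

\begin{utheorem}[Collins \cite{Collins}]
If $d\ge71$ then every finite subgroup of $\GL_d(\mathbf{C})$ has an abelian normal subgroup of index at most $(d+1)!$.
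\end{utheorem}

\begin{lemma}
\label{lemma:many_classes}
We have $x\le\ell^{O(1)}\log k(Q)$.
\end{lemma}

\begin{proof}
Let $R$ be the soluble radical of $Q$, and let $z=\log|Q:R|$. Since $\Phi(R)\le\Phi(Q)=1$, Keller's theorem gives
\[ \log k(Q)\ge\beta(x-z)-z. \]
It is therefore enough to show that $z\le\ell^{O(1)}\log k(Q)$, and we may assume that $R\ne Q$.

Suppose that the socle of $Q/R$ has $t$ simple factors. The group $Q/R$ acts faithfully on its socle, and $|\Aut(S)|\le|S|^{\log|S|}$ for each factor $S$. By Proposition~\ref{prop:simple} and the inequality $\log t\le\ell$, we have $z\le\ell^{O(1)}t$. On the other hand, conjugate elements of the socle have supports in the same orbit of $Q$ on sets of simple factors. Proposition~\ref{prop:alternating} and the theorem of Babai and Pyber now give $t\le\ell^{O(1)}\log k(Q)$.
\end{proof}

This lemma is not enough when $s$ is close to $x$. In that case most prime divisors of $|Q|$ are large and occur to a small power, and we can exploit this. Say that a prime divisor $p$ of $|Q|$ is \emph{light} if $p\ge x^{1/2}$, the exponent of $p$ in $|Q|$ is at most $x^{1/100}$, and $p$ divides the order of no non-abelian composition factor of $Q$.

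\begin{lemma}
\label{lemma:light}
If $x$ exceeds a suitable absolute constant and there are $j$ light primes, then $\log k(Q)\ge\frac{1}{12}j\log x$.
\end{lemma}

\begin{proof}
Let $p$ be light, and let $V_p$ be the highest factor of order divisible by $p$ in a chief series of $Q$. It is elementary abelian of order $p^d$, where $d\le x^{1/100}$. Pass to the quotient in which $V_p$ is a normal Sylow $p$-subgroup. There the centralizer of $V_p$ is the direct product of $V_p$ and a normal $p'$-subgroup. Factoring out the latter, we obtain a quotient $Q_p$ of $Q$ such that $Q_p/V_p$ is a $p'$-subgroup of $\GL_d(p)$.

Being a $p'$-group, $Q_p/V_p$ also embeds in $\GL_d(\mathbf{C})$. By Collins's theorem, $Q_p$ has a metabelian normal subgroup of index at most $\max\bigl(72!,(d+1)^d\bigr)$. For large $x$ this is at most $|V_p|^{1/8}$, because $p^{1/8}\ge x^{1/16}$.

Let $X$ be the image of $Q$ in the direct product of the groups $Q_p$, and let $v=\prod_p|V_p|$. Then $v$ divides $|X|$, and $X$ has a metabelian normal subgroup $M$ of index $J\le v^{1/8}$. We have $k(M)\ge|M:M'|$ and $k(M)\ge|M'|/|M:M'|$, so $k(M)\ge|M|^{1/3}$. Hence
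\[ k(Q)\ge k(X)\ge (v/J)^{1/3}/J\ge v^{1/6}. \]
Since $v\ge x^{j/2}$, the lemma follows.
\end{proof}

\begin{proposition}
\label{prop:frattini}
Each of $x$, $s$ and $\log k(G)$ is at most $\ell^{O(1)}$. So is $\log|V|$, for every abelian chief factor $V$ of $G$.
\end{proposition}

\begin{proof}
In bounding $x$ we may assume that $x\ge\ell^D$, where $D$ is a large absolute constant. By Proposition~\ref{prop:few_primes}, the number of prime divisors of $|Q|$ that are not light is at most
\[ x^{1/2}+x^{99/100}+\ell^{O(1)}\le3x^{99/100}. \]
Suppose that $s\ge6x^{99/100}$. Then at least $s/2$ primes are light, and $4x/s\le x^{1/100}$. Lemma~\ref{lemma:light} and Corollary~\ref{cor:sums}(i) give
\[ \frac{s}{24}\log x\le\log m+\frac{s}{100}\log x. \]
This is impossible for large $D$, since $s>\ell>\log m$. Therefore $s<6x^{99/100}$. As $\log4x\le\ell$, Lemma~\ref{lemma:many_classes} and Corollary~\ref{cor:sums}(i) now give
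\[ x\le\ell^{O(1)}\bigl(\ell+6x^{99/100}\ell\bigr), \]
and so $x\le\ell^{O(1)}$.

The bound on $s$ follows because $s\le x$. Applying Corollary~\ref{cor:sums}(i) to $G$ itself, we get $\log k(G)\le\log m+s\ell\le\ell^{O(1)}$. Finally, the nilpotent normal subgroup $\Phi(G)$ centralizes $V$. So the orbits of $G$ on $V$ have length at most $2^x$, and $|V|\le2^xk(G)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:eigenvalue}}
\label{sec:eigenvalue}

This section is independent of the preceding ones, and $K$ and $p$ are as in the theorem. Recall that the components of a finite group are its subnormal quasisimple subgroups. They commute with one another, and their product is called the layer.

\begin{lemma}
\label{lemma:primitive}
Let $H\le\GL_d(K)$ be finite, irreducible and primitive, with centre $Z$, components $L_1,\ldots,L_j$ and layer $E$. Let $y\ge\max(4,d,\log|H|)$. Then $K^d$ has an $E$-submodule $U_1\otimes\cdots\otimes U_j$, where each $U_i$ is a faithful irreducible $L_i$-module. Moreover $j\le\log d$, and $|H:E|\le|Z|\,2^{O((\log y)^2)}$.
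\end{lemma}

\begin{proof}
By Clifford's theorem, every normal subgroup of $H$ acts homogeneously. So an irreducible $E$-submodule is faithful for $E$, and it has the stated form. Each $U_i$ has dimension at least $2$, whence $j\le\log d$.

Every abelian normal subgroup of $H$ consists of scalars. The Fitting subgroup $F$ of $H$ is therefore a $p'$-group with centre $Z$. It has class at most $2$, since otherwise the last non-central term of its lower central series would be abelian. A faithful irreducible representation of such a group has degree $|F:Z|^{1/2}$ \cite[Theorem~2.31]{Isaacs}, so $|F:Z|\le d^2$. Since $Z$ is cyclic and central,
\[ |H:\Cent_H(F)|\le|\Aut(F/Z)|\,|\Hom(F/Z,Z)|\le d^{4\log d+2}. \]
We also have
\[ |\Out(E/Z(E))|\le j!\prod_{i=1}^j|\Out(L_i/Z(L_i))|=2^{O((\log y)^2)}. \]
An automorphism of the perfect group $E$ that is trivial on $E/Z(E)$ is trivial, and $\Cent_H(FE)=Z$. Hence any element of $\Cent_H(F)$ that induces an inner automorphism of $E/Z(E)$ lies in $EZ$. The bound on $|H:E|$ follows.
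\end{proof}

Call a quasisimple group \emph{natural} if it is a quotient of $\bG^\sigma$, where $\bG$ is a simply connected simple algebraic group in characteristic $p$ and $\sigma$ is a Steinberg endomorphism. The next lemma is a form of the averaging formula in \cite{Lehrer,NiemeyerPraeger}.

\begin{lemma}
\label{lemma:tori}
There is a random abelian subgroup $T$ of $\bG^\sigma$ such that a uniformly random element of $T$ has the same distribution as the semisimple part of a uniformly random element of $\bG^\sigma$.
\end{lemma}

\begin{proof}
Let $t\in\bG^\sigma$ be semisimple, and let $\mathbf{L}$ be its centralizer in $\bG$. By theorems of Steinberg \cite[\S\S8, 14, 15]{Steinberg}, $\mathbf{L}$ is a connected reductive group, and it has as many $\sigma$-stable maximal tori as $\mathbf{L}^\sigma$ has unipotent elements. In other words, the number of $\sigma$-stable maximal tori $\bT$ of $\bG$ containing $t$ equals the number of elements of $\bG^\sigma$ with semisimple part $t$. We may therefore choose $\bT$ with probability $|\bT^\sigma|/|\bG^\sigma|$ and set $T=\bT^\sigma$.
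\end{proof}

For the other quasisimple groups we use the bounds of Landazuri and Seitz \cite{LandazuriSeitz}, in the following weak form. If a simple group of Lie type has rank $r$ over $\F_q$, and has a non-trivial projective representation of degree $d$ in characteristic not dividing $q$, then $r\log q=O(\log d)$.

\begin{lemma}
\label{lemma:other}
Let $L\le\GL_d(K)$ be a finite irreducible quasisimple group that is not natural, and let $y\ge\max(4,d,\log|L|)$. Then the proportion of elements of $L$ having $1$ as an eigenvalue is at least $2^{-O((\log y)^2)}$.
\end{lemma}

\begin{proof}
Since $L\le\SL_d(K)$ we have $|Z(L)|\le d$. With finitely many exceptions, $L/Z(L)$ is either alternating or of Lie type in characteristic other than $p$. In the latter case $\log|L|=O((\log y)^2)$ by the bounds just quoted. The same holds for the exceptions, and for $A_n$ if $n<10+5\log d$. In all these cases the identity element alone gives the result. So we assume that $L/Z(L)=A_n$, where $n\ge10+5\log d$. Note that $n\le\log|L|\le y$.

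For $5\le a\le n$, let $L(a)$ be the derived group of the preimage in $L$ of the alternating group on $\{1,\ldots,a\}$. It is quasisimple. Suppose that $a\ge10$ and that $U$ is a non-trivial irreducible $L(a)$-module. We claim that the restriction of $U$ to $L(a-5)$ has a composition factor of dimension at most $\frac12\dim U$.

To see this, let $B$ be the derived group of the preimage of the alternating group on $\{a-4,\ldots,a\}$. Then $B\le L(a)$, and $B$ commutes with $L(a-5)$ by the three subgroup lemma. The group $B$ is perfect and acts non-trivially on $U$, so it does not act unipotently. Hence $U$ has a composition factor $U'\otimes U''$ for $B\times L(a-5)$ with $\dim U'\ge2$, and $U''$ is the required factor.

Applying the claim at most $\log d$ times, we find $a\ge n-5\log d$ such that $K^d$ has a trivial composition factor for $L(a)$. Every element of $L(a)$ then has $1$ as an eigenvalue. One such element $g$ maps to a cycle of length $a$ or $a-1$, whichever is odd. Its class in $L$ has proportion $1/|\Cent_L(g)|$, and
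\[ |\Cent_L(g)|\le d\,n\,(n-a+1)!=2^{O((\log y)^2)}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eigenvalue}]
An irreducible submodule of $K^d$ is induced from a primitive irreducible module for a subgroup of index at most $d$. We replace $H$ by the image of this subgroup on that module. The hypotheses are preserved, and we lose a factor of at most $d\le y$ in the proportion.

We may now use the notation of Lemma~\ref{lemma:primitive}. The centre $Z$ is a cyclic group of scalars, so $|Z|\le e$, and
\begin{equation}
\label{eq:layer}
|H:E|\le e\,2^{O((\log y)^2)}.
\end{equation}
Choose $h_i\in L_i$ independently and uniformly, so that $h_1\cdots h_j$ is uniform on $E$. Let $I$ be the set of $i$ for which $L_i$ is natural, and let $U_I=\bigotimes_{i\in I}U_i$.

The element $h_I=\prod_{i\in I}h_i$ has the same eigenvalues on $U_I$ as its $p'$-part. By Lemma~\ref{lemma:tori}, applied to each $i\in I$ independently, this $p'$-part is distributed as a uniform element of a random abelian subgroup $T$ of $\prod_{i\in I}L_i$. Each such $T$ has a common eigenvector in $U_I$, on which it acts by a homomorphism $T\to K^\times$. The image is cyclic and is generated by an eigenvalue of an element of $H$. So the kernel has index at most $e$. It follows that $h_I$ has $1$ as an eigenvalue on $U_I$ with probability at least $1/e$. (This is also true if $I$ is empty.)

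There are at most $\log y$ indices $i\notin I$. By Lemma~\ref{lemma:other}, the probability that each of the corresponding $h_i$ has $1$ as an eigenvalue on $U_i$ is at least $2^{-O((\log y)^3)}$. When both of these independent events occur, $h_1\cdots h_j$ fixes a non-zero vector of $U_1\otimes\cdots\otimes U_j$. Together with \eqref{eq:layer}, this proves the theorem.
\end{proof}

\section{Bounds on the Fitting subgroup}
\label{sec:fitting}

We return to the notation of \S\ref{sec:prelim} and \S\ref{sec:frattini}, and set
\[ \Lambda=m\,2^{(\log\ell)^3}. \]
Since $\Lambda\ge\ell$, the quantities in Proposition~\ref{prop:frattini} are all at most $\Lambda^{O(1)}$.

It is a familiar fact that a $p$-element of small order with few fixed points can act only on abelian $p$-groups of small rank; see \cite{Khukhro}. In the Fitting subgroup itself, our inequalities provide such elements only with order quasi-polynomial in $m$, which is too large. A typical element of $G$ has much smaller order, and the next lemma allows us to use it instead.

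\begin{lemma}
\label{lemma:chief}
Let $V$ be an abelian chief factor of $G$. A random element of $G$ has a non-zero fixed vector in $V$ with probability at least $\Lambda^{-O(1)}$.
\end{lemma}

\begin{proof}
Let $|V|=p^d$, and let $H=G/\Cent_G(V)\le\GL_d(p)$. By Proposition~\ref{prop:frattini}, both $d$ and $\log|H|\le x$ are at most $\ell^{O(1)}$. Suppose that $h\in H$ has an eigenvalue of order $e$. Every primitive $e$th root of unity is then an eigenvalue of some generator of $\langle h\rangle$. By Lemma~\ref{lemma:generators}(i) these generators have at most $md$ eigenvalues between them. So $\varphi(e)\le md$ and $e\le2(md)^2$. Now apply Theorem~\ref{thm:eigenvalue} with $y=\ell^{O(1)}$.
\end{proof}

\begin{proposition}
\label{prop:rank}
Let $N\le M$ be normal subgroups of $G$ such that $W=M/N$ is elementary abelian of order $p^w$. Then $w\le\Lambda^{O(1)}$.
\end{proposition}

\begin{proof}
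For $g\in G$, let $a(g)$ be the dimension of the generalized eigenspace of $g$ on $W$ for the eigenvalue $1$. By Proposition~\ref{prop:frattini}, the $G$-module $W$ has at least $w/\ell^{O(1)}$ composition factors. Lemma~\ref{lemma:chief} therefore gives $\E\,a(g)\ge2\theta w$ for some $\theta$ with $\Lambda^{-O(1)}\le\theta\le1/2$. Since $a(g)\le w$, it follows that
\[ \P\bigl(a(g)\ge\theta w\bigr)\ge\theta. \]

Let $b=2m(s+1)/\theta$, so that $b\le\Lambda^{O(1)}$. Applying Lemma~\ref{lemma:euler} to the least power of $p$ that is at least $b$, we see that the $p$-part of $|g|$ is less than $b$ with probability at least $1-\theta/2$. The elements satisfying both conditions form a union of conjugacy classes of total proportion at least $\theta/2$. One of these classes has proportion at least $\theta/(2k(G))$, and so its elements $g$ satisfy
\[ |\Cent_G(g)|\le2k(G)/\theta. \]

On its generalized eigenspace such an element $g$ is unipotent of order less than $b$, so its Jordan blocks there have size less than $b$. Hence $\dim\Cent_W(g)\ge\theta w/b$. By Lemma~\ref{lemma:quotient} we have $|\Cent_W(g)|\le|\Cent_{G/N}(gN)|\le|\Cent_G(g)|$. Therefore
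\[ w\le(b/\theta)\log\bigl(2k(G)/\theta\bigr)\le\Lambda^{O(1)}. \qedhere \]
\end{proof}

It remains to bound exponents. The following lemma shows that an abelian normal subgroup of large exponent forces many elements to have large order.

\begin{lemma}
\label{lemma:exponent}
Let $A$ be an abelian normal subgroup of exponent $p^a>1$ in a finite $p$-group $M$. If $M$ centralizes $A/A^{p^2}$, then at least half of the elements of $M$ have order divisible by $p^a$.
\end{lemma}

\begin{proof}
Let $q=p^{a-1}$ and let $h\in M$. In additive notation $h$ acts on $A$ as $1+\Delta$, where $\Delta A\subseteq p^2A$, and
\[ \sum_{i=0}^{q-1}(1+\Delta)^i=\sum_{i=1}^{q}\binom{q}{i}\Delta^{i-1}. \]
The exponent of $p$ in $i$ is at most $i-1$, so its exponent in $\binom qi$ is at least $a-i$. The $i$th term on the right therefore maps $A$ into $p^{a+i-2}A$, and vanishes if $i\ge2$. Hence $(hz)^q=h^qz^q$ for all $z\in A$. Since $z\mapsto z^q$ is a non-trivial endomorphism of $A$, at most $1/p$ of the elements of the coset $hA$ have order dividing $q$.
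\end{proof}

\begin{proposition}
\label{prop:fitting}
We have $\log|G|\le\Lambda^{O(1)}$.
\end{proposition}

\begin{proof}
Let $F$ be the Fitting subgroup of $G$. Then $\log|G:F|\le x$, and $|F|$ has at most $s$ prime divisors. So it suffices to bound $\log|P|$, where $P$ is a non-trivial Sylow $p$-subgroup of $F$. Note that $\log p\le x$, since $p$ divides $|G:\Phi(G)|$. Let $r=\Lambda^{O(1)}$ be an integer bounding $w$ in Proposition~\ref{prop:rank}.

By Thompson's critical subgroup theorem \cite[Ch.~5, Theorem~3.11]{Gorenstein}, $P$ has a characteristic subgroup $D$ such that $\Cent_P(D)=Z(D)$ and $D/Z(D)$ is elementary abelian. Let $A=Z(D)$, and let $p^a$ be its exponent. Proposition~\ref{prop:rank} applies to $D/A$ and to $A/A^p$. So $A$ is generated by $r$ elements, $D$ is generated by $2r$ elements, and $|D|\le p^{r(a+1)}$. Hence
\begin{equation}
\label{eq:critical}
|P|\le|A|\,|\Aut(D)|\le p^{r(a+1)(2r+1)}.
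\end{equation}

Let $M=\Cent_P(A/A^{p^2})$, which has index at most $p^{2r^2}$ in $P$. The subgroup $M\times O_{p'}(F)$ has index at most $2^xp^{2r^2}$ in $G$, and by Lemma~\ref{lemma:exponent} at least half of its elements have order divisible by $p^a$. Lemma~\ref{lemma:euler} now gives
\[ p^a\le m(s+1)\,2^{x+1}p^{2r^2}. \]
Thus $a\le\Lambda^{O(1)}$, and the result follows from \eqref{eq:critical}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main}, \ref{thm:frattini} and~\ref{thm:kappa}}
\label{sec:proofs}

All three theorems are clear for the trivial group.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Taking logarithms in Proposition~\ref{prop:fitting}, we obtain
\[ \ell=2+\log m+\log\log|G|=O\bigl(\log m+(\log\ell)^3\bigr). \]
Since $(\log\ell)^3/\ell\to0$ as $\ell\to\infty$, it follows that
\begin{equation}
\label{eq:ell}
\ell=O(\log2m).
\end{equation}
Hence $\log|G|\le(2m)^{O(1)}$, as required.
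\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frattini}]
The first assertion follows from Proposition~\ref{prop:frattini} and \eqref{eq:ell}. If $G$ is soluble, then Keller's theorem and Corollary~\ref{cor:sums}(i), applied to $G/\Phi(G)$, give
\[ \beta x\le\log m+s\log(4x/s). \]
Since $(s+1)!\le2^x$, the ratio $s/x$ tends to $0$ as $x\to\infty$. So the last term is at most $\beta x/2$ once $x$ exceeds an absolute constant, and therefore $x=O(\log2m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
By Proposition~\ref{prop:frattini} there is an absolute constant $D\ge2$ such that $s+1\le\ell^D$. Taking $\delta=1/D$ in Corollary~\ref{cor:sums}(ii), and using \eqref{eq:ell}, we get
\[ \log\bigl(1/\kappa(G)\bigr)\le D\log m+3D^2\ell=O(\log2m). \qedhere \]
\end{proof}

\section{Final remarks and open problems}
\label{sec:final}

\subsection*{Remarks on the exponents}
We have made no attempt to optimize the constants, and the value of $c$ given by our proof of Theorem~\ref{thm:main} is very small. The groups of Kov\'acs and Leedham-Green show that it cannot exceed $3$. What is the best exponent, either in general or for $p$-groups?

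In Theorem~\ref{thm:frattini}, the symmetric groups show that the exponent in the bound for $\log|G:\Phi(G)|$ must be at least $2$. Does every exponent greater than $2$ suffice? We also do not know whether $k(G)$ is bounded by a polynomial in $m(G)$.

\subsection*{Remarks on character degrees}
It is natural to ask whether every finite group has at least $c(\log|G|)^c$ irreducible characters of the same degree. Our argument does not answer this question. It depends on the fact that the order of an element divides the order of its centralizer, and on the use of one element to control a whole module in Proposition~\ref{prop:rank}. We see no counterpart to the second step for characters.

\subsection*{Remarks on linear groups}
The term $(\log y)^3$ in Theorem~\ref{thm:eigenvalue} comes from several crude estimates. Is the proportion of elements with a non-zero fixed vector always at least $(2de)^{-C}$, whatever the order of $H$?

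\begin{thebibliography}{99}

\bibitem{BabaiPyber} L. Babai and L. Pyber, \emph{Permutation groups without exponentially many orbits on the power set}, J. Combin. Theory Ser. A 66 (1994), 160--168.

\bibitem{BMT} B. Baumeister, A. Mar\'oti and H. P. Tong-Viet, \emph{Finite groups have more conjugacy classes}, Forum Math. 29 (2017), 259--275.

\bibitem{BBW} S. R. Blackburn, J. R. Britnell and M. Wildon, \emph{The probability that a pair of elements of a finite group are conjugate}, J. London Math. Soc. (2) 86 (2012), 755--778.

\bibitem{Collins} M. J. Collins, \emph{On Jordan's theorem for complex linear groups}, J. Group Theory 10 (2007), 411--423.

\bibitem{Craven} D. A. Craven, \emph{Symmetric group character degrees and hook numbers}, Proc. London Math. Soc. (3) 96 (2008), 26--50.

\bibitem{Damele} M. Damele, \emph{A proof of Markel's $S_3$ conjecture}, arXiv:2612.05453 (2026).

\bibitem{Gorenstein} D. Gorenstein, \emph{Finite Groups}, second edition, Chelsea, New York, 1980.

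\bibitem{Isaacs} I. M. Isaacs, \emph{Character Theory of Finite Groups}, Academic Press, New York, 1976.

\bibitem{Jaikin05} A. Jaikin-Zapirain, \emph{On two conditions on characters and conjugacy classes in finite soluble groups}, J. Group Theory 8 (2005), 267--272.

\bibitem{Jaikin11} A. Jaikin-Zapirain, \emph{On the number of conjugacy classes of finite nilpotent groups}, Adv. Math. 227 (2011), 1129--1143.

\bibitem{Keller} T. M. Keller, \emph{Finite groups have even more conjugacy classes}, Israel J. Math. 181 (2011), 433--444.

\bibitem{Khukhro} E. I. Khukhro, \emph{$p$-Automorphisms of Finite $p$-Groups}, Cambridge University Press, 1998.

\bibitem{KLT} R. Kn\"orr, W. Lempken and B. Thielcke, \emph{The $S_3$-conjecture for solvable groups}, Israel J. Math. 91 (1995), 61--76.

\bibitem{KLG} L. G. Kov\'acs and C. R. Leedham-Green, \emph{Some normally monomial $p$-groups of maximal class and large derived length}, Quart. J. Math. Oxford (2) 37 (1986), 49--54.

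\bibitem{LandazuriSeitz} V. Landazuri and G. M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974), 418--443.

\bibitem{Lehrer} G. I. Lehrer, \emph{Rational tori, semisimple orbits and the topology of hyperplane complements}, Comment. Math. Helv. 67 (1992), 226--251.

\bibitem{MalleTesterman} G. Malle and D. Testerman, \emph{Linear Algebraic Groups and Finite Groups of Lie Type}, Cambridge University Press, 2011.

\bibitem{Markel} F. M. Markel, \emph{Groups with many conjugate elements}, J. Algebra 26 (1973), 69--74.

\bibitem{Moreto} A. Moret\'o, \emph{Complex group algebras of finite groups: Brauer's Problem~1}, Adv. Math. 208 (2007), 236--248.

\bibitem{NeumannPraeger} P. M. Neumann and C. E. Praeger, \emph{Derangements and eigenvalue-free elements in finite classical groups}, J. London Math. Soc. (2) 58 (1998), 564--586.

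\bibitem{Nguyen} H. N. Nguyen, \emph{Multiplicities of conjugacy class sizes of finite groups}, J. Algebra 341 (2011), 250--255; arXiv:1102.4107.

\bibitem{NiemeyerPraeger} A. C. Niemeyer and C. E. Praeger, \emph{Estimating proportions of elements in finite groups of Lie type}, J. Algebra 324 (2010), 122--145.

\bibitem{Pyber} L. Pyber, \emph{Finite groups have many conjugacy classes}, J. London Math. Soc. (2) 46 (1992), 239--249.

\bibitem{Rowley} P. Rowley, \emph{Finite groups admitting a fixed-point-free automorphism group}, J. Algebra 174 (1995), 724--727.

\bibitem{Steinberg} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).

\bibitem{Zhang} J. Zhang, \emph{Finite groups with many conjugate elements}, J. Algebra 170 (1994), 608--624.

\end{thebibliography}

\end{document}
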